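\documentclass[a4paper]{amsart}

\title{Conformal dimension of self-similar carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L10; Secondary 28A78, 28A80, 03D78}
\keywords{Conformal dimension, combinatorial modulus, Bedford-McMullen carpets, fractal squares}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\capa}{cap}

\newcommand{\eps}{\epsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Cdim}{\mathcal{C}\mathrm{dim}}
\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

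\begin{document}

\begin{abstract}
We give a variational formula for the conformal dimension (Assouad or Hausdorff) of an arbitrary self-similar Bedford--McMullen carpet, and an algorithm which calculates it to any required accuracy. No symmetry or connectedness is assumed. We also characterize topologically the carpets of conformal dimension one.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec-intro}

The carpets of Bedford and McMullen~\cite{Bed,McM} are made by cutting the unit square into an $n\times m$ grid, discarding some of the rectangles, and repeating in those that remain. For $n>m$, Mackay~\cite{Mac11} found their conformal Assouad dimension: it is either zero or equal to the Assouad dimension, for which he gave a formula. He pointed out that the self-similar case $n=m$ is open, for the Assouad and the Hausdorff versions of conformal dimension alike. That case is the subject of this paper.

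Fix an integer $n\geq 2$ and a non-empty set $A\subset\{0,1,\ldots,n-1\}^2$. The associated carpet, also known as a fractal square, is
\[
	S=\bigg\{\sum_{i=1}^\infty a_i n^{-i} : a_i\in A\bigg\}\subset[0,1]^2 .
\]
We write $\Cdim_H(S)$ and $\Cdim_A(S)$ for the infima of the Hausdorff and Assouad dimensions of the quasi-symmetric images of $S$; see~\cite{MT} for background.

Upper bounds for these numbers are well understood. By work of Keith and Kleiner (unpublished) and Carrasco Piaggio~\cite{CP13}, $\Cdim_A(S)$ is the critical exponent of a sequence of combinatorial moduli. (See also~\cite{Mur}, and~\cite{Nek} for a related description.) These moduli are submultiplicative, so finite calculations give upper bounds which converge to the true value.

Lower bounds are harder, because curves crossing two neighbouring small squares have no reason to meet. When $A$ has the symmetries of the square, one can make them meet by reflecting. This is how Bourdon and Kleiner~\cite{BK} and Kwapisz~\cite{Kwa} treat the standard Sierpi\'nski carpet, and symmetry plays a similar role in~\cite{Kig} and~\cite{AER}. For a general set $A$, to our knowledge, no finite calculations were known to give lower bounds converging to the true value.

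Our first result supplies such bounds. Let
\[
	A_k=n^{k-1}A+\cdots+nA+A\subset\{0,1,\ldots,n^k-1\}^2
\]
index the squares kept at stage $k$. A \emph{pattern} is a non-empty subset of some $A_k$. A sequence of patterns $B_1,B_2,\ldots\subset A_k$ defines the compact set
\[
	S(B_1,B_2,\ldots)=\bigg\{\sum_{i=1}^\infty b_i n^{-ki}: b_i\in B_i\bigg\}\subset S .
\]
We say that a non-empty family $\cB$ of patterns in $A_k$ \emph{percolates} if this set contains a continuum for every sequence taken from $\cB$. (Continua always have more than one point.) The \emph{$p$-modulus} of $\cB$ is the value of a finite convex program:
\[
	\Mod_p(\cB)=\min\bigg\{\sum_{a}\rho(a)^p : \rho\geq 0,\ \sum_{a\in B}\rho(a)\geq 1 \text{ for all } B\in\cB\bigg\}.
\]

\begin{theorem}\label{thm-main}
	For every self-similar carpet $S$,
	\[
		\Cdim_H(S)=\Cdim_A(S)=\sup\big\{p\geq1:\Mod_p(\cB)\geq1\text{ for some percolating }\cB\big\},
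	\]
	where $\cB$ ranges over families in all the $A_k$, and $\sup\emptyset=0$.
\end{theorem}

For connected carpets the first equality is due to Eriksson-Bique~\cite{EB}. From now on we speak simply of the conformal dimension of $S$.

The families built in the proof percolate for reasons that can be checked in finite time. This leads to the following.

\begin{theorem}\label{thm-alg}
	There is an algorithm which, given $n$, $A$ and a rational $\eps>0$, returns an interval of length less than $\eps$ containing the conformal dimension of $S$.
\end{theorem}

Together with~\cite{Mac11}, this calculates the conformal Assouad dimension of every Bedford--McMullen carpet. Both theorems are proved in Section~\ref{sec-cdim}.

Here are two examples. Let $S_1$ be the standard Sierpi\'nski carpet, with $n=3$. The family consisting of the top row and the bottom row percolates. Its $p$-modulus is $2\cdot3^{1-p}$, so we recover the familiar lower bound $1+\log_3 2$. If we add a column to the family, it no longer percolates, since alternating a row with a column produces a Cantor set. The true value is larger~\cite{Kwa}, so better families exist at higher levels.

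Let $S_2$ be the carpet with $n=7$ in which the central block of width $5$ and height $3$ is discarded. It is homeomorphic to $S_1$ and has Hausdorff dimension $\log_7 34$. This time the four full rows are optimal: we will see that the conformal dimension of $S_2$ is exactly $1+\log_7 4$.

The same method determines when the conformal dimension is one. For connected, locally connected, approximately self-similar spaces, this is known to happen if local cut points are well spread~\cite{CP14}, and not to happen if they are absent in a quantitative sense~\cite{Mac10}. Complete answers have been found for hyperbolic groups without $2$-torsion~\cite{CM} and for post-critically finite hyperbolic rational maps~\cite{Park}. For carpets the answer is purely topological.

\begin{theorem}\label{thm-one}
	Suppose that $S$ is not totally disconnected. Then its conformal dimension is one if and only if some countable set meets every continuum in $S$.
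\end{theorem}

We prove this in Section~\ref{sec-one}. (A totally disconnected carpet has conformal dimension zero.)

The main idea is to use translations where earlier work uses reflections. A curve in $S$ which is not straight meets many of its own translates by a fine lattice, and these translates form a net. In the plane, two curves which run along the same corridor of small squares, in the same homology class modulo two, must be joined by this net \emph{inside the corridor}. So a single bent curve lets us glue curves together, knowing only a finite amount of information about each. This is carried out in Section~\ref{sec-stable}. We then find a dichotomy. Either bent curves carry a definite share of the modulus and gluing is available, or they do not and the conformal dimension comes from a family of parallel lines.

Several ingredients have precedents. Lau, Luo and Rao~\cite{LLR} used translates of a bent curve to classify fractal squares topologically, and the fact that sums of bent continua have interior appears in~\cite{BJJ}. Lower bounds from measures on curves go back to Pansu~\cite{Pan}. Our strong windows are a finite analogue of the generic curves of Bourdon and Kleiner~\cite{BK}, and we select them by an averaging device borrowed from Patterson~\cite{Pat}.

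Our formula is not a closed form, and we give no bound on the running time of the algorithm. In particular, we do not improve the numerical estimates for $S_1$. The proofs use planarity in an essential way, and we make no claim about sponges.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminary results}\label{sec-prelim}

Distances are measured in the supremum norm, except where discs are involved. The letter $C$ denotes a constant which may change from line to line. If $A$ is a single point there is nothing to prove. If $A$ is the whole grid, our results follow from Proposition~\ref{prop-lower} and the family of all rows. We exclude these two cases.

It is convenient to work with the periodic set $H=S+\Z^2$, which satisfies $nH\subset H$. For a pattern $B\subset A_k$, put $\widehat B=B+n^k\Z^2$. We identify $a\in\widehat A_k$ with the closed square $n^{-k}(a+[0,1]^2)$, and call it a \emph{level $k$ square}. Here $A_0=\{0\}$, so the level $0$ squares are all the unit squares of the integer grid. We call these \emph{tiles}, and measure the distance between tiles from centre to centre. Magnifying by $n^k$ turns level $k+m$ squares into level $m$ squares. For $B\subset A_k$ and $B'\subset A_m$ we write $B\circ B'=n^mB+B'\subset A_{k+m}$.

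A finite union of totally disconnected compact sets is totally disconnected. So a compact set $X$ contains a continuum as soon as $X+\Z^2$ does. We use this without comment.

A \emph{chain} of level $m$ is a finite sequence of level $m$ squares in which consecutive squares intersect. It is a \emph{walk} if consecutive squares coincide or share a side. We often identify a chain with the set of its squares, or with their union. For $k\leq m$, the \emph{level $k$ shadow} of a chain is obtained by replacing each square by the level $k$ square containing it. The shadow of a walk is a walk. If the level $k$ shadow of a chain is not a walk, then the chain contains a point of $n^{-k}\Z^2$.

The modulus of a family of chains of one level is defined just as for patterns, and a weight $\rho$ satisfying the constraints is called \emph{admissible}. Modulus is monotone and subadditive. Also $\Mod_p(\Gamma)\leq\Mod_p(\Gamma')$ if every member of $\Gamma$ contains a member of $\Gamma'$. For $p>1$, with $p'=p/(p-1)$, the minimax theorem gives the dual formula
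\begin{equation}\label{eq-dual}
	\Mod_p(\Gamma)^{-1/p}=\min\|f\|_{p'} ,
\end{equation}
where the minimum is over all random members of $\Gamma$, and $f(a)$ is the probability that the random member contains $a$.

Let $\cC$ be the family of chains in $[-1,2]^2$ whose first square lies in $[0,1]^2$ and whose last square meets the boundary of $[-1,2]^2$. Let $M_p(m)$ be the $p$-modulus of the level $m$ chains in $\cC$, and set
\[
	Q=\inf\{p>1: M_p(m)\ra0\text{ as }m\ra\infty\}.
\]
The constant weight $n^{-m}$ shows that $1\leq Q\leq2$.

For a level $k$ square $P$, let $3P$ be the concentric square with three times the side. By rescaling an optimal weight for $M_p(m)$ we get a weight $\rho_P$ on the level $k+m$ squares in $3P$, with $\sum\rho_P^p\leq M_p(m)$. It gives mass at least $1$ to every chain which has a square in $P$ and is not contained in $3P$. The next two lemmas are standard (compare~\cite{BK}).

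\begin{lemma}\label{lem-compose}
	Let $k\geq2$, and let $\Gamma$ be a family of level $k+m$ chains of diameter at least $1$, whose level $k$ shadows belong to a family $\Gamma'$. Then for $p>1$,
	\[ \Mod_p(\Gamma)\leq9^{p-1}\Mod_p(\Gamma')M_p(m). \]
\end{lemma}
\begin{proof}
	If $\sigma$ is admissible for $\Gamma'$, then $\sum_P\sigma(P)\rho_P$ is admissible for $\Gamma$. On each square at most nine terms of this sum are non-zero.
\end{proof}

\begin{lemma}\label{lem-critical}
	For $p>1$, we have $M_p(m)\ra0$ if and only if $9^{p-1}M_p(k)<1$ for some $k\geq2$. If $Q>1$, then the series $\sum_m z^mM_Q(m)$ converges for $0<z<1$ and diverges for $z=1$.
\end{lemma}
\begin{proof}
	The first claim follows from Lemma~\ref{lem-compose}. The condition $9^{p-1}M_p(k)<1$ is open in $p$, so it fails at $p=Q$ when $Q>1$. Thus $M_Q(k)\geq1/9$ for all $k\geq2$. For $p>Q$ the sequence $M_p(m)$ is bounded, and H\"older's inequality gives $M_Q(m)\leq C(9n^{2m})^{1-Q/p}$. Letting $p$ decrease to $Q$, we see that $M_Q(m)$ grows subexponentially.
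\end{proof}

For the upper bound we use the following theorem of Carrasco Piaggio~\cite{CP13}. Let $X$ be a compact Ahlfors regular space, and fix sufficiently large constants $\lambda$ and $a$. Choose nested maximal $a^{-i}$-separated sets $X_i\subset X$, and join two points of $X_i$ if their distance is at most $\lambda a^{-i}$. Let $\widetilde M_p(m)$ be the supremum, over $i$ and $x\in X_i$, of the $p$-modulus of the paths in $X_{i+m}$ from $B(x,a^{-i})$ to the complement of $B(x,2a^{-i})$. Then the Ahlfors regular conformal dimension of $X$, which is at least $\Cdim_A(X)$, equals $\inf\{p:\liminf_m\widetilde M_p(m)=0\}$.

\begin{proposition}\label{prop-upper}
	We have $\Cdim_A(S)\leq Q$. If $S$ is totally disconnected, then $\Cdim_A(S)=0$.
\end{proposition}
\begin{proof}
	Apply the theorem above to $X=S$, with $a=n^c$ for an integer $c$. Replace each point of a path in $X_{i+m}$ by a square of level $c(i+m)-c_1$ containing it. For a suitable constant $c_1$ the result is a chain, and each square contains boundedly many points of $X_{i+m}$. For a suitable constant $c_2$, this chain starts in one of boundedly many squares $P$ of level $ci+c_2$, and leaves $3P$. Therefore $\widetilde M_p(m)\leq CM_p(cm-c_1-c_2)$, which proves the first claim.

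	If $S$ is totally disconnected, then for some $m$ there are no level $m$ chains in $\cC$, since a Hausdorff limit of such chains would be a continuum in $H$. After rescaling, no chain of level $j+m$ has diameter greater than $3n^{-j}$. So $S$ is uniformly disconnected, and $\Cdim_A(S)=0$ by~\cite[Theorem~4.1]{Tys}.
\end{proof}

The lower bound is a version of Pansu's argument~\cite{Pan}.

\begin{proposition}\label{prop-lower}
	If $\cB$ percolates and $\Mod_p(\cB)\geq1$ for some $p\geq1$, then $\Cdim_H(S)\geq p$. If moreover $p>1$, then no countable set meets every continuum in $S$.
\end{proposition}
\begin{proof}
	Since $S$ contains a continuum, $\Cdim_H(S)\geq1$. So assume that $p>1$, and that $\cB$ consists of patterns in $A_k$. By~\eqref{eq-dual} there is a random pattern in $\cB$ with $\sum f^{p'}\leq1$. Every pattern in $\cB$ has at least two elements, so $f<1$ everywhere. Fix $1<s<p$. Then $\theta=\sum f^{s'}<1$.

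	Let $B_1,B_2,\ldots$ be independent copies of the random pattern, and let $X=S(B_1,B_2,\ldots)$. For a square $P$ of level $kj$, let $\nu(P)$ be the probability that $X$ meets $P$. If this happens, then $P$ or one of its eight neighbours belongs to $B_1\circ\cdots\circ B_j$. By independence, the sum of $\nu(P)^{s'}$ over the squares of level $kj$ is at most $9^{s'}\theta^j$. In particular, $X$ almost surely misses any given countable set. As $X$ contains a continuum, this proves the second claim.

	Let $\phi$ be a quasi-symmetric map defined on $S$. Let $\ell(X)>0$ be the largest diameter of the $\phi$-image of a component of $X$. This is an upper semicontinuous function of $(B_i)$, and we denote its expectation by $c>0$. Let $\cP$ be any finite cover of $S$ by squares whose levels are multiples of $k$, and put $d(P)=\diam\phi(P\cap S)$. The sum of $d(P)$ over those $P\in\cP$ which meet $X$ is at least $\ell(X)$. Taking expectations,
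	\[
		c\leq\sum_{P\in\cP}d(P)\nu(P)\leq\bigg(\sum_{P\in\cP}d(P)^s\bigg)^{1/s}\bigg(\frac{9^{s'}}{1-\theta}\bigg)^{1/s'} .
	\]
	Now take a finite cover of $\phi(S)$ by open sets $U$. Each $\phi^{-1}(U)$ meets boundedly many squares $P$ of a level $kj$ for which $n^{-kj}$ is comparable to $\diam\phi^{-1}(U)$. By quasi-symmetry these satisfy $d(P)\leq C\diam U$. So $\sum(\diam U)^s$ is bounded below, and $\dim_H\phi(S)\geq s$.
\end{proof}

Finally, we describe the straight lines in $H$. Call a square of the grid $n^{-1}\Z^2$ \emph{deleted} if it is not a level $1$ square. For a primitive vector $v=(v_1,v_2)\in\Z^2$, put $\pi_v(x,y)=v_2x-v_1y$. Call a digit $i\in\{0,\ldots,n-1\}$ \emph{free} for $v$ if the set $\pi_v^{-1}\big((\frac in,\frac{i+1}n)+\Z\big)$ misses the interior of every deleted square.

The interior of a deleted square projects onto an open interval of length $(|v_1|+|v_2|)/n$ with endpoints in $n^{-1}\Z$. So only finitely many $v$ have free digits. Let $t$ be the largest number of free digits of any $v$, or $t=1$ if there are none. (For $v=(1,0)$ the free digits correspond to the full rows of $A$.)

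\begin{lemma}\label{lem-lines}
	\leavevmode
	\begin{enumerate}
		\item If $1<p<1+\log_nt$, then some percolating family has $\Mod_p>1$.
		\item For $k\geq1$, at most $Ck\,t^kn^k$ level $k$ squares lie within $n^{-k}$ of some segment of length at least $1$ in $H\cap[-1,2]^2$.
		\item If $t=1$, then some countable set meets every segment in $H$.
	\end{enumerate}
\end{lemma}
\begin{proof}
	(1) Choose $v$ with $t$ free digits. For a word $u$ of $k$ free digits, let $I_u$ be the open interval of length $n^{-k}$ with left endpoint $0.u$ in base $n$. Let $B_u$ be the set of grid squares of side $n^{-k}$ in $[0,1]^2$ whose interior contains a point $z$ with $\pi_v(z)\in I_u+\Z$. For such a point, none of $z,nz,\ldots,n^{k-1}z$ lies in a deleted square, so $B_u\subset A_k$. In the same way $B_{uu'}\subset B_u\circ B_{u'}$. The squares of $\widehat B_u$ cover the closure of $\pi_v^{-1}(I_u)$. Hence $S(B_{u_1},B_{u_2},\ldots)+\Z^2$ always contains a line, and the family of all $B_u$ percolates. If $u$ is chosen uniformly, then $f\leq Ct^{-k}$ and $\sum f\leq Cn^k$. So $\sum f^{p'}\leq Ct^{-k(p'-1)}n^k$, which is less than $1$ for large $k$.

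	(2) Let $\sigma\subset H$ be a segment of length at least $1$. The segments $n^j\sigma$ lie in $H$, so they miss the interiors of the deleted squares. Therefore the direction of $\sigma$ is rational, and is given by a primitive vector $v$ with $|v_1|+|v_2|\leq n$. For $j\geq1$, the segment $n^j\sigma$ covers a whole closed geodesic in $\R^2/\Z^2$. So, writing $y=\pi_v(\sigma)$, for each $j\geq1$ either $n^{j+1}y\in\Z$ or the $(j+1)$st digit of $y$ is free. In a bounded range, such numbers $y$ can be covered by $Ckt^k$ intervals of length $n^{-k}$. Each interval accounts for at most $Cn^k$ squares.

	(3) If $t=1$, there are only countably many such $y$. Any segment in $H$ has length at least $1$ after magnification by a power of $n$, so all segments in $H$ lie on countably many lines. Take a countable dense subset of each line.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
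\section{Stable patterns}\label{sec-stable}

In this section we give a finite criterion for a family of patterns to percolate.

Consider a walk of tiles whose first and last tiles are at distance at least $3$. Its \emph{type} is the quadruple $\tau=(V,s,s',E)$. Here $V$ is the set of tiles it visits, $s$ and $s'$ are its first and last tiles, and $E$ is the set of sides of tiles that it crosses an odd number of times. A chain of any level \emph{realizes} $\tau$ if its level $0$ shadow is a walk from $s$ to $s'$ which stays in $V$, and $E$ is the set of sides that this walk crosses an odd number of times.

A \emph{window} is a pair of types $w=(\tau,\tau')$ such that the last tile of $\tau$ is the first tile of $\tau'$. It has three \emph{marked tiles}: the first tile of $\tau$, the common tile, and the last tile of $\tau'$. A chain realizes $w$ if it is the concatenation of chains realizing $\tau$ and $\tau'$. The square at which these two parts are joined is the \emph{junction}. We do not distinguish a window from its integer translates unless its position matters.

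We say that $w$ \emph{occurs at level $k$} in a chain if the level $k$ shadow, magnified by $n^k$, has two consecutive subwalks whose types form $w$. In this case a subchain, magnified by $n^k$, realizes $w$.

Let $\Delta=\Delta(w)$ be the Euclidean diameter of the union of the tiles of $w$. We call $w$ \emph{bent} if there is a closed disc, with rational centre and rational radius $r$, such that:
\begin{itemize}
	\item $r^2\geq4\Delta$, and the disc misses the tiles of $w$;
	\item the concentric disc of radius $r+1$ lies in the triangle spanned by the centres of the marked tiles.
\end{itemize}
Since $2r\leq\Delta$, this forces $r\geq8$ and $\Delta\geq16$. Say that a chain is \emph{$\delta$-wide} if three of its points span a triangle containing a disc of radius $\delta$.

\begin{lemma}\label{lem-bent}
	For each $\delta>0$ there is a $j$ with the following property. If a $\delta$-wide chain in $[-1,2]^2$ has level at least $j$, and its level $j$ shadow is a walk, then a bent window occurs in it at level $j$.
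\end{lemma}
\begin{proof}
	For some $i=i(\delta)$, the disc of radius $\delta/2$ concentric with the given one contains a square of the grid $n^{-i}\Z^2$. Since $A$ is not the whole grid, this square contains a disc of radius $r_0=n^{-i-1}/4$ which misses every square of level greater than $i$. Take the part of the level $j$ shadow that runs through the three given points, cut it at the middle one, and magnify by $n^j$. We get a window with $\Delta\leq5n^j$, and a disc of radius $r_0n^j$. Both conditions above hold once $j$ is large in terms of $\delta$.
\end{proof}

We draw a walk as the polygonal path through the centres of its squares. Two walks of the same level whose drawings meet have a square in common.

\begin{lemma}\label{lem-loop}
	Let $\omega$ be a walk realizing a bent window, with $\Delta$ as above, and let $s$ be a tile. There is a closed walk, made of squares from $\omega+\Z^2$, which avoids $s$ and winds once around it, and which neither meets nor winds around any tile at distance at least $10\Delta$ from $s$.
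\end{lemma}
\begin{proof}
	We first show that $\omega$ meets many of its translates. Let $z$ and $r$ be the centre and radius of the disc. This disc misses $\omega$ and lies in the convex hull of $\omega$. So every point of $\omega$ is at Euclidean distance between $r$ and $\Delta$ from $z$. Define $\eta\in(0,\pi/2)$ by $\sin(\eta/2)=r/(2\Delta)$.

	Follow the argument of $\omega-z$ continuously along $\omega$. If its range had length less than $\pi+\eta$, then in some direction $\omega$ would extend at most $\Delta\sin(\eta/2)=r/2$ beyond $z$, which is impossible. So along some subpath the argument changes by exactly $\pi+\eta$. Closing this subpath with its chord gives a loop which winds once around $z$. The chord subtends the angle $\pi-\eta$ at $z$, and its endpoints are at distance at least $r$ from $z$. So the line $L$ containing the chord is at distance at least $r\sin(\eta/2)=r^2/(2\Delta)\geq2$ from $z$. It follows that the open disc $U$ of radius $2$ about $z$ lies in a component $G$ of $\R^2\setminus(\omega\cup L)$, and that $G$ lies in the convex hull of $\omega$.

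	Let $h$ be an affine function which vanishes on $L$ and is positive on $U$. Let $x,y\in\omega$ be points where $h$ is least and greatest, and note that $h(x)\leq0$. Suppose that $x+u\in U$. Then $h>0$ on $\omega+u$, so this path misses $L$. It contains the point $x+u\in G$. It also contains $y+u$, which is outside $G$ because $h(y+u)>h(y)$. Hence $\omega+u$ meets $\omega$.

	Let $e_1,e_2$ be the standard basis. Choose $u\in\Z^2$ so that $u$, $u+e_1$ and $u+e_2$ all lie in $U-x$. Then $\omega+u+e_i$ meets both $\omega$ and $\omega+e_i$. Let $c$ be the centre of a square of $\omega$; after an integer translation, $c\in s$. For $i=1,2$ we obtain a walk in $\omega+\Z^2$ from $c$ to $c+e_i$ which stays within Euclidean distance $2\Delta$ of $c$.

	Let $J$ be the least integer greater than $2\Delta+1$. Go once around the boundary of $c+[-J,J]^2$, replacing each unit step by a translate of one of these two walks, traversed forwards or backwards. Each step is altered by a homotopy inside a disc of radius $2\Delta$ centred on the boundary. These discs miss $s$, and they miss the tiles at distance at least $10\Delta$ from $s$.
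\end{proof}

The next lemma is the heart of the gluing. What matters is that the connecting walk uses no tiles outside $V$.

\begin{lemma}\label{lem-join}
	Let $\omega$ be a level $m$ walk realizing a bent window, with $\Delta$ as above. Let $\alpha$ and $\alpha'$ be level $m$ walks realizing the same type $(V,s,s',E)$, where $s$ and $s'$ are at distance at least $10\Delta$. Then some walk in $\omega+\Z^2$, lying inside the tiles of $V$, has a square in common with $\alpha$ and a square in common with $\alpha'$.
\end{lemma}
\begin{proof}
	Let $\beta$ be the closed walk around $s$ given by Lemma~\ref{lem-loop}. Shift its drawing by $\frac14n^{-m}(1,1)$. Now it crosses $\alpha$ and $\alpha'$ transversally, and each crossing takes place in a square common to the two walks concerned. As $\beta$ winds once around the start of $\alpha$, and not around its end, it crosses $\alpha$ an odd number of times.

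	Join $\alpha$ to $\alpha'$ by a segment in $s$ and a segment in $s'$, to form a closed curve $\zeta$. These two segments miss $\beta$. Inside the union of the tiles of $V$, the curve $\zeta$ is homotopic to the polygon through tile centres given by the shadows of $\alpha$ and $\alpha'$. This polygon uses each of its edges an even number of times. So $\zeta$ has even winding number about every interior point of a tile not in $V$.

	Cut $\beta$ into arcs at those of its squares which lie in tiles not in $V$. (If there are none, leave $\beta$ whole.) One of these arcs crosses $\alpha$ an odd number of times. By the previous paragraph it crosses $\zeta$ an even number of times, and so it crosses $\alpha'$ too. Both crossings lie in tiles of $V$, so the part of the arc between them is the required walk.
\end{proof}

A \emph{scheme} is a pair $(\cW,D)$, where $\cW$ is a finite set of windows containing a bent window $w_0$, and $D\geq10\Delta(w_0)$ is an integer. A level $k$ walk is a \emph{witness} for $w\in\cW$ if it realizes $w$ and can be cut, at its junction and possibly elsewhere, into pieces with the following properties.
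\begin{enumerate}
	\item[(a)] The centres of the first and last squares of each piece are at distance at least $Dn^{-k}$.
	\item[(b)] The level $0$ shadow of each piece visits at most two tiles.
	\item[(c)] After magnification by $n^k$, the types of any two consecutive pieces form a window in $\cW$.
\end{enumerate}
A pattern $B\subset A_k$ is \emph{stable} for the scheme if $\widehat B$ contains a witness for every $w\in\cW$.

\begin{proposition}\label{prop-stable}
	Any non-empty family of patterns in $A_k$ which are stable for the same scheme percolates.
\end{proposition}
\begin{proof}
	Call a pattern $B'\subset A_m$ \emph{complete} if every window in $\cW$ is realized by a walk in $\widehat{B'}$. The pattern $A_0$ is complete. We claim that if $B$ is stable and $B'$ is complete, then $B\circ B'$ is complete.

	Let $w\in\cW$, and let $\gamma$ be a witness for $w$ in $\widehat B$, with pieces $\gamma_1,\ldots,\gamma_r$. Magnify by $n^k$, so that $\gamma_i$ becomes a walk of tiles. Let $\tau_i$ be its type and $V_i$ its set of tiles. The squares of $\widehat{B'}$ inside these tiles are magnified squares of $\widehat{B\circ B'}$.

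	By (c), for $1\leq i<r$ there is a walk $\alpha_i\alpha'_{i+1}$ in $\widehat{B'}$ realizing $(\tau_i,\tau_{i+1})$. Let $x_i$ be its junction. Let $x_0$ be the first square of $\alpha_1$, and $x_r$ the last square of $\alpha'_r$. For $1<i<r$, the walks $\alpha'_i$ and $\alpha_i$ both realize $\tau_i$. The first starts at $x_{i-1}$ and the second ends at $x_i$. Also, $\widehat{B'}$ contains a walk realizing $w_0$, together with all its integer translates. So by (a) and Lemma~\ref{lem-join} there is a walk in $\widehat{B'}$ from $x_{i-1}$ to $x_i$ inside the tiles of $V_i$. For $i=1$ and $i=r$, the walks $\alpha_1$ and $\alpha'_r$ already do this.

	Concatenate these $r$ walks and undo the magnification. We get a walk in $\widehat{B\circ B'}$. Its $i$th part stays inside the squares of $\gamma_i$, and begins and ends inside the first and last of them. By (b), the level $0$ shadows of this part and of $\gamma_i$ cross the same sides an odd number of times. As $\gamma$ was cut at its junction, the new walk realizes $w$. This proves the claim.

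	If $B_1,B_2,\ldots$ are stable, it follows by induction that each $B_1\circ\cdots\circ B_j$ is complete. A Hausdorff limit of the resulting walks realizing $w_0$ is a continuum in $S(B_1,B_2,\ldots)+\Z^2$.
\end{proof}

Witnesses are easy to find. Call a window a \emph{$D$-window} if, in each of its two types, the first and last tiles are at distance at least $D$ and any two tiles are at distance at most $6D$. Up to translation there are finitely many $D$-windows.

\begin{lemma}\label{lem-witness}
	Let $(\cW,D)$ be a scheme, and let $\gamma$ be a level $k$ walk realizing $w\in\cW$. Suppose that $\gamma$ is at distance more than $7Dn^{-k}$ from $\Z^2$, and that every $D$-window occurring in $\gamma$ at level $k$ belongs to $\cW$. Then $\gamma$ is a witness for $w$.
\end{lemma}
\begin{proof}
	The first hypothesis forces $7D<n^k$. Magnify by $n^k$ and cut $\gamma$ at its junction. The two ends of each half are at distance at least $2n^k>D$.

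	In each half, mark the first tile, and then repeatedly mark the first subsequent tile at distance $D$ from the previous mark. Cut at all the marks up to and including the last one that is at distance at least $D$ from the end. There is a further mark after this one, and all further marks are within $D$ of the end. So the final piece stays within $3D$ of the end. Thus every piece has its ends at least $D$ apart, and any two of its tiles are within $6D$ of each other. This gives (a) and (c).

	At the original scale each piece has diameter at most $7Dn^{-k}<1$. If its shadow visited three tiles, it would cross both a horizontal and a vertical line of the integer grid. It would then be within $7Dn^{-k}$ of $\Z^2$. This gives (b).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conformal dimension}\label{sec-cdim}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
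If $S$ is totally disconnected, then no family percolates, and all three quantities vanish by Proposition~\ref{prop-upper}. Otherwise $\{A\}$ percolates and has $1$-modulus equal to $1$. By Propositions~\ref{prop-upper} and~\ref{prop-lower}, the supremum in the theorem satisfies
\[
	1\leq\sup\leq\Cdim_H(S)\leq\Cdim_A(S)\leq Q .
\]
So we may assume that $Q>1$. It suffices to find, for each $1<p<Q$, a percolating family with $\Mod_p>1$.

We have to decide which windows carry a definite share of the critical modulus. Since this might vary with the level, we take an average. Fix a sequence $z_i\nearrow1$ and a non-principal ultrafilter. For a sequence of numbers $x_m\geq0$, define
\[
	\langle x_m\rangle=\lim_i\frac{\sum_m z_i^m\,x_m}{\sum_m z_i^m\,M_Q(m)}\in[0,\infty],
\]
where the limit is along the ultrafilter. This mean is linear and monotone, and $\langle M_Q(m)\rangle=1$. By Lemma~\ref{lem-critical}, the denominators are finite and tend to infinity. Hence the mean is unchanged if we shift the sequence or alter finitely many terms.

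For a family $\Gamma$ of chains of various levels, let $\Gamma_m$ consist of those of level $m$, and put
\[
	\capa(\Gamma)=\big\langle\Mod_Q(\Gamma_m)\big\rangle .
\]
This capacity is monotone and finitely subadditive, and $\capa(\cC)=1$. Call a window \emph{strong} if the chains realizing it, in a fixed position, have positive capacity. Otherwise call it \emph{weak}.

\begin{lemma}\label{lem-cap}
	Let $\Gamma$ be a family of chains of diameter at least $1$, all lying in one bounded set, and let $k\geq2$.
	\begin{enumerate}
		\item If the level $k$ shadows of all members of $\Gamma$ of large level belong to a family $\Gamma'$, then $\capa(\Gamma)\leq9\Mod_Q(\Gamma')$.
		\item If all members of $\Gamma$ come within $n^{-k}$ of a point $z$, then $\capa(\Gamma)\leq Ck^{1-Q}$, where $C$ depends only on $n$.
		\item The members of $\Gamma$ whose level $k$ shadow is not a walk, or in which a weak window occurs at level $k$, form a family of capacity zero.
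	\end{enumerate}
\end{lemma}
\begin{proof}
	(1) Apply Lemma~\ref{lem-compose} and take the mean, recalling that $Q\leq2$.

	(2) For $1\leq j\leq k$, let $\cP_j$ be the set of level $j+3$ squares which meet the boundary of the square $z+[-n^{-j},n^{-j}]^2$. Its size is bounded in terms of $n$. The squares $3P$ with $P\in\cP_j$ lie at distance between $\frac34n^{-j}$ and $\frac54n^{-j}$ from $z$, and these annuli are disjoint for different $j$. For each $j$, a chain in $\Gamma$ of level $m\geq k+3$ has a square inside some $P\in\cP_j$, and is not contained in $3P$. So the weight $\frac1k\sum_j\sum_{P\in\cP_j}\rho_P$ is admissible, and
	\[
		\Mod_Q(\Gamma_m)\leq Ck^{-Q}\sum_{j=1}^kM_Q(m-j-3).
	\]
	Now take the mean.

	(3) By (2), the members of $\Gamma$ through any given point have capacity zero. Applying this to finitely many points of $n^{-k}\Z^2$ deals with shadows which are not walks. Only finitely many windows, in finitely many positions, can occur at level $k$. Fix one of them, say $w$. The modulus of the level $m$ chains in which it occurs is at most the modulus of the level $m-k$ chains realizing $w$. If $w$ is weak, the mean of the latter is zero.
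\end{proof}

There are now two possibilities.

\vspace{2mm}
\noindent\textbf{Case 1:} every bent window is weak.

By Lemmas~\ref{lem-bent} and~\ref{lem-cap}(3), for each $\delta>0$ the $\delta$-wide chains in $\cC$ have capacity zero. So the other chains in $\cC$ have capacity one.

Fix $k\geq2$. If $\delta$ is small enough, then every chain in $\cC$ of large level which is not $\delta$-wide lies within $n^{-k}$ of a segment of length at least $1$ in $H\cap[-1,2]^2$. Indeed, suppose that chains in $\cC$ have levels tending to infinity, and fail to be $\delta_i$-wide with $\delta_i\ra0$. Any Hausdorff limit of them is a continuum in $H\cap[-1,2]^2$ of diameter at least $1$ whose points are all collinear, and so is such a segment.

The level $k$ shadow of a chain in $\cC$ has at least $n^k$ squares. Give weight $n^{-k}$ to the squares counted in Lemma~\ref{lem-lines}(2). By Lemma~\ref{lem-cap}(1),
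\[
	1\leq Ck\,t^kn^k\,n^{-kQ}.
\]
As $k$ is arbitrary, $Q\leq1+\log_nt$. Lemma~\ref{lem-lines}(1) now provides the required families.

\vspace{2mm}
\noindent\textbf{Case 2:} some bent window $w_0$ is strong.

Choose an integer $D\geq10\Delta(w_0)$, and let $\cW$ consist of $w_0$ and all the strong $D$-windows. Then $(\cW,D)$ is a scheme. Fix a position for each $w\in\cW$, and let $\Gamma(w,k)$ be the family of level $k$ witnesses for $w$. We claim that
\begin{equation}\label{eq-blowup}
	\Mod_p\big(\Gamma(w,k)\big)\ra\infty\quad\text{as }k\ra\infty .
\end{equation}

Start with the chains realizing $w$, which have capacity $2c$ for some $c>0$. Discard those described in Lemma~\ref{lem-cap}(3). Also discard those which come within $9Dn^{-k}$ of $\Z^2$; by Lemma~\ref{lem-cap}(2), their capacity tends to zero as $k\ra\infty$. For large $k$ the remaining chains have capacity at least $c$. By Lemma~\ref{lem-witness}, their level $k$ shadows belong to $\Gamma(w,k)$.

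Let $\rho$ be admissible for $\Gamma(w,k)$, and put $I=\sum\rho^p$. Given $\delta>0$, there are at most $I\delta^{-p}$ squares on which $\rho>\delta$. By Lemma~\ref{lem-cap}(2), the chains whose shadows contain one of these have capacity at most $CI\delta^{-p}k^{1-Q}$. The witnesses which contain none of them have $Q$-modulus at most $\delta^{Q-p}I$. So Lemma~\ref{lem-cap}(1) gives
\[
	c\leq\big(C\delta^{-p}k^{1-Q}+9\delta^{Q-p}\big)I .
\]
With $\delta=k^{(1-Q)/Q}$, the bracket is $(C+9)\delta^{Q-p}$, which tends to zero. This proves~\eqref{eq-blowup}.

By~\eqref{eq-dual}, for each $w\in\cW$ there is a random witness whose probabilities $f_w$ satisfy $\|f_w\|_{p'}\ra0$ as $k\ra\infty$. Reduce all these witnesses modulo $n^k\Z^2$, and let $B\subset A_k$ be their union. Then $B$ is a random stable pattern. If $w$ has $N_w$ tiles, then the probabilities $f$ for $B$ satisfy
\[
	\|f\|_{p'}\leq\sum_{w\in\cW}N_w\|f_w\|_{p'},
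\]
and this is less than $1$ for large $k$. So the stable patterns in $A_k$ have $p$-modulus greater than $1$. They percolate by Proposition~\ref{prop-stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-alg}]
Lau, Luo and Rao~\cite{LLR} show that one can decide in finitely many steps whether $S$ is totally disconnected. If it is, the answer is $0$. If not, we have just seen that the answer is $Q$, and we run two searches in parallel.

The first search lists the rational $p>1$ for which there are a $k\geq2$ and a rational weight $\rho$, admissible for the level $k$ chains in $\cC$, with $9^{p-1}\sum\rho^p<1$. By Lemma~\ref{lem-critical}, the infimum of this list is $Q$.

The second search begins with the number $1+\log_nt$. It then lists the rational $p>1$ for which there exist:
\begin{itemize}
	\item a scheme, with a disc showing that $w_0$ is bent;
	\item finitely many patterns in some $A_k$, with witnesses showing that they are stable;
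	\item rational probabilities on these patterns for which $\sum f^{p'}<1$.
\end{itemize}
These are finite data, and if they are valid this can be confirmed in finite time. Every number in this list is at most $Q$, by Lemma~\ref{lem-lines}(1) and Propositions~\ref{prop-stable} and~\ref{prop-lower}. If $Q=1$, or if Case~1 above holds, then $1+\log_nt=Q$. In Case~2 every rational $p\in(1,Q)$ appears. So the supremum of the list is $Q$.

We stop when an entry of the first list is seen to be within $\eps$ of an entry of the second.
\end{proof}

We can now justify the value claimed for the carpet $S_2$. Here $t=4$, so $Q\geq1+\log_74>\log_36$. A chain realizing a bent window crosses a horizontal row of tiles. At level $m$, give weight $3^{-m}$ to the squares all of whose digits lie in the middle three rows. There are $6^m$ such squares in each tile, and a chain crossing a row of tiles contains at least $3^m$ of them. So the level $m$ chains realizing the window have $Q$-modulus at most $C(6\cdot3^{-Q})^m$. This sequence is summable, and hence has mean zero. We are therefore in Case~1, and $Q=1+\log_74$.

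%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conformal dimension one}\label{sec-one}

The argument here follows that of Section~\ref{sec-cdim}. The role of families of capacity zero is played by families of continua which all meet one countable set.

\begin{proof}[Proof of Theorem~\ref{thm-one}]
Since $S$ contains a continuum, its conformal dimension is at least one. If it is greater than one, then by Theorem~\ref{thm-main} and Proposition~\ref{prop-lower} no countable set meets every continuum in $S$.

Conversely, suppose that no countable set meets every continuum in $S$. By Theorem~\ref{thm-main}, it suffices to find a percolating family with $\Mod_p>1$ for some $p>1$. By Lemma~\ref{lem-lines}(1) we may assume that $t=1$.

A \emph{limit} of a window, in a given position, is a Hausdorff limit of walks which realize it and whose levels tend to infinity. Call the window \emph{thin} if some countable set meets all its limits, and \emph{thick} otherwise. Using Lemma~\ref{lem-lines}(3), choose a countable set $Z$ which contains $\Z^2$, meets every segment in $H$, and meets every limit of every thin window in every position. Enlarge it so that $n^{-1}Z\subset Z$.

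\begin{lemma}\label{lem-thick}
	Suppose that walks $\gamma_i$, with levels tending to infinity, converge to a continuum $K$ which misses $Z$. Fix $k$. Then for all large $i$, every window occurring in $\gamma_i$ at level $k$ is thick.
\end{lemma}
\begin{proof}
	Otherwise one thin window occurs at level $k$, in the same position, in infinitely many $\gamma_i$. The corresponding subwalks, magnified by $n^k$, subconverge to a limit of this window. This limit lies in $n^kK$ and meets $Z$. So $K$ meets $n^{-k}Z\subset Z$, which is a contradiction.
\end{proof}

By assumption, some continuum $K\subset S$ misses $Z$. It is not a segment, so it contains three points which are not collinear. It also misses $n^{-m}\Z^2$, so two level $m$ squares with a common point in $K$ coincide or share a side. As $K$ is connected, there is a walk whose squares are exactly the level $m$ squares meeting $K$. These walks converge to $K$, and they are all $\delta$-wide for a fixed $\delta>0$. By Lemmas~\ref{lem-bent} and~\ref{lem-thick}, there is a thick bent window $w_0$.

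Choose an integer $D\geq10\Delta(w_0)$, and let $\cW$ consist of $w_0$ and all the thick $D$-windows. Fix $z\in[0,1]^2$. Each $w\in\cW$ is thick, so it has a limit $K_w$ which misses the countable set $Z\cup(z+\Z^2)$. Choose $d(z)>0$ so that every $K_w$ is at distance more than $2d(z)$ from both $\Z^2$ and $z+\Z^2$.

Let $k$ be large in terms of $z$. Take the level $k$ shadow of a walk sufficiently far along the sequence converging to $K_w$. This shadow stays at distance more than $d(z)$ from $\Z^2$ and from $z+\Z^2$. By Lemmas~\ref{lem-thick} and~\ref{lem-witness}, it is a witness for $w$. Reducing these witnesses modulo $n^k\Z^2$ and taking their union, we obtain a stable pattern $B_z\subset A_k$ whose squares miss the ball of radius $d(z)$ about $z$.

Finitely many of these balls, with centres $z_1,\ldots,z_r$, cover $[0,1]^2$. Take $k$ large enough for all of them. Then no element of $A_k$ belongs to all of $B_{z_1},\ldots,B_{z_r}$. These patterns percolate by Proposition~\ref{prop-stable}. If we choose one of them uniformly, then $f\leq1-1/r$, and so
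\[
	\sum f^{p'}\leq|A_k|\Big(1-\frac1r\Big)^{p'}<1
\]
for $p$ close enough to $1$. By~\eqref{eq-dual}, the family has $p$-modulus greater than $1$.
\end{proof}

\end{document}
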